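# Admissible $p$-adic $L$-functions of arbitrary slope for $\mathrm{GL}(n)$ and $\mathrm{GL}(n)\times\mathrm{GL}(m)$, and unbalanced triple products

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p$ be a prime, and let $\Pi$ be a cohomological cuspidal representation of $\mathrm{GL}(n)$ over $\mathbb Q$, of regular weight and of finite slope at $p$. We construct a $p$-adic $L$-function which interpolates all the critical values of $\Pi$ and has growth $O(\log^h)$, where $h$ is the gap between the Newton and Hodge polygons. This is the growth conjectured by Panchishkin. The rank and the slope are arbitrary, and no self-duality is assumed.

The construction extends to products $\Pi\times\Sigma$ with $\Sigma$ ordinary of smaller rank, under a condition on the weights. In particular it gives cyclotomic $p$-adic $L$-functions for unbalanced triple products with non-ordinary factors.

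The functions are Mellin transforms of admissible measures. We obtain these by pairing one class of finite slope with an ordinary family of Eisenstein classes.

**Contents**

1. Introduction
2. Generalities on Rankin–Selberg products
3. Statement of the problem
4. Statement of the Main Result
5. Distributions and admissible measures
6. Eisenstein series and their cohomology
7. Choice of auxiliary forms
8. An integral representation
9. The $U_p$-operator and the Eisenstein family
10. Criterion of admissibility and end of the proof

## 1. Introduction

### Why leave the ordinary case?

A motive with a critical value should have a $p$-adic $L$-function at every prime of good reduction. At ordinary primes this is the conjecture of Coates and Perrin-Riou [CPR]. In general the function is unbounded, and Panchishkin [Pa94] predicted its growth from the Newton and Hodge polygons. For a general automorphic representation of large rank, not even one ordinary prime is known to exist. An existence theorem for all such representations therefore has to allow positive slope.

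### Our data: two cuspidal representations

We take cohomological cuspidal representations $\Pi$ of $\mathrm{GL}(n)$ and $\Sigma$ of $\mathrm{GL}(m)$ over $\mathbb Q$, with $n>m$. The first has any finite slope at $p$, and the second is ordinary. The case $m=1$ is that of the standard $L$-function. The case $(n,m)=(4,2)$ contains Garrett's triple products.

### Earlier work

For $\mathrm{GL}(2)$, admissible measures were constructed by Amice–Vélu [AV] and Višik [Vi]. For $\mathrm{GL}(3)$, Loeffler and Williams [LW] treated the nearly ordinary case, and Dimitrakopoulou and Rockwood [DR] the case of small slope. These two papers are the closest to the present one.

In higher rank the known constructions need a special structure. Examples are Shalika models [BDW], products $\mathrm{GL}(n)\times\mathrm{GL}(n-1)$ [Ja, LS], and products $\mathrm{GL}(n)\times\mathrm{GL}(n)$ over fields containing a CM field [Li].

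Our starting point is Panchishkin's paper [Pa06] on triple products of positive slope. It uses Siegel–Eisenstein series and requires balanced weights, as does the ordinary construction of Hsieh and Yamana [HY]. For unbalanced weights, the functions of Hsieh [Hs] and Andreatta–Iovita [AI] interpolate central values and have no cyclotomic variable.

## 2. Generalities on Rankin–Selberg products

Fix an isomorphism $\mathbb C\simeq\overline{\mathbb Q}_p$. Let $\psi$ be the character of $\mathbb A/\mathbb Q$ with $\psi_\infty(x)=e^{2\pi ix}$. "Almost all" means all but finitely many.

### Weights

A *cuspidal representation of rank $n$* will mean a cuspidal automorphic representation $\pi$ of $\mathrm{GL}_n(\mathbb A)$ whose archimedean parameter restricts on $\mathbb C^\times$ to
$$\bigoplus_i z^{a_i}\bar z^{a_{n+1-i}},\qquad a_1>\dots>a_n,\quad a_i\in\mathbb Z .$$
Thus $\pi|\cdot|^{(n-1)/2}$ is cohomological, and $\pi_f$ is defined over $\overline{\mathbb Q}$ [Cl].

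The $a_i$ are the *weights* of $\pi$. The intervals $[a_{n+1-i},a_i]$ with $i\le n/2$ are its *segments*. The *centre* $c(\pi)=(a_i+a_{n+1-i})/2$ does not depend on $i$. If $n$ is odd, the parameter contains one character $x^a\,\mathrm{sgn}(x)^e$. We call $a$ the *middle weight* and $(-1)^e$ the *sign*.

Put $\delta(\pi)=\min_i(a_i-a_{i+1})$, with $\delta(\pi)=\infty$ if $n=1$. We say that $\pi$ has *regular weight* if $\delta(\pi)\ge2$. This means that its coefficient system has regular highest weight.

### Refinements

Write $\mathrm{Ind}(\alpha)$ for normalized induction from the lower triangular Borel subgroup. A *refinement* of $\pi$ is a tuple $\alpha=(\alpha_1,\dots,\alpha_n)$ of characters of $\mathbb Q_p^\times$ such that $\pi_p$ is a quotient of $\mathrm{Ind}(\alpha)$. If $\pi_p$ is unramified, every ordering of its Satake parameters is a refinement. The refinement is *ordinary* if $\mathrm{ord}_p\,\alpha_i(p)=-a_i$ for all $i$. Ramified characters are allowed.

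### The weight space

Put
$$Y=\mathbb Z_p^\times/\{\pm1\},\qquad X=\mathrm{Hom}_{cont}(Y,\overline{\mathbb Q}_p^\times),\qquad \Lambda=\mathbb Z_p[[Y]]\otimes_{\mathbb Z_p}\overline{\mathbb Q}_p .$$
The ring $\Lambda$ is a finite product of principal ideal domains, and $X$ is its set of maximal ideals.

Let $\chi$ be a Hecke character unramified outside $p\infty$, with $\chi_\infty(x)=x^j$. We call $j$ its *weight*, and identify $\chi$ with the point $y\mapsto\chi_p(y)y^j$ of $X$. For any $x\in X$ and $q\ne p$, let $x_q$ be the unramified character with $x_q(q)=x(q)^{-1}$. This agrees with $\chi_q$ when $x=\chi$.

For $J\subset\mathbb Z$, let $X_J$ be the set of characters with weight in $J$. Let $X_{J,v}\subset X_J$ consist of those whose conductor divides $p^v$.

### Critical values

Let $\Pi,\Sigma$ have weights $a_i,b_k$ and refinements $\alpha,\beta$. For $\chi$ of weight $j$, put $c_{ik}=a_i+b_k+j$. Call $(i,k)$ *positive* if $c_{ik}\ge1$.

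The point $s=0$ is critical for $L(s,\Pi\times\Sigma\chi)$ exactly when the following two conditions hold.

- Of any two distinct pairs $(i,k)$ and $(n+1-i,m+1-k)$, exactly one is positive.
- If $nm$ is odd, the pair of middle weights is positive if and only if the two signs agree.

The critical weights $j$ form an interval $J$, on which the set of positive pairs is constant. We call $j$ *central* if $c(\Pi)+c(\Sigma)+j=\frac12$. The other parity of twists is obtained by twisting $\Sigma$ by an odd character of $p$-power conductor.

We modify the critical values in the manner of [CPR]:
$$
\mathcal L(\Pi\times\Sigma\chi)=\Big[L^{(p)}(s,\Pi\times\Sigma\chi)\prod_{(i,k)\ \mathrm{positive}}\frac{\Gamma(c_{ik})\,(2\pi \sqrt{-1})^{-c_{ik}}}{\gamma(s,\alpha_i\beta_k\chi_p,\psi_p)}\Big]_{s=0}.\tag{1}
$$
Here $L^{(p)}$ includes every finite Euler factor except the one at $p$, and $\gamma$ is Tate's factor. We extend $\mathcal L$ multiplicatively to formal sums $\pi_1\boxplus\dots\boxplus\pi_s$ in each variable.

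By [JS], [Sha] and the functional equation, we have:

**(NV)** If all the characters $\alpha_i\beta_k\chi_p$ are ramified and $j$ is critical, then (1) is finite. It is nonzero if $j$ is not central.

When $\beta$ is ordinary, the *slope* of the pair is
$$h=\sum_{(i,k)\ \mathrm{positive}}\big(\mathrm{ord}_p\,\alpha_i(p)+a_i\big).\tag{2}$$
It is the valuation of an eigenvalue of an integrally normalized $U_p$-operator, so $h\ge0$.

## 3. Statement of the problem

### To interpolate the values (1) by a function of type $O(\log^h)$

Following Mahnkopf [Ma], one can complete $\Sigma$ to an Eisenstein series and use a Rankin–Selberg integral for two consecutive ranks. The integral is a product of several $L$-values. If all of them are twisted by $\chi$, one obtains a bound only for their product, and the slopes of all the factors enter that bound. We therefore twist only the constituent $\Sigma$.

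### The ingredients of the method

- **An ordinary family of Eisenstein classes.** It comes from Hida's theory [Hi], in the form given by Ash and Stevens [AS]. We do not compute its normalization.
- **Congruences with the exact slope $h$.** We deepen the level only in those directions of the flag variety in which the family moves. The use of the open orbit follows [LW], [DR] and [LS], and the local integral is evaluated by [LLSS].
- **Comparison with a sum of forms of rank at most two.** This shows that the unknown normalization is a quotient of Iwasawa functions. Chen [Ch] used such comparisons for algebraicity, and [LW] use one for archimedean factors.
- **Translation by characters of finite order.** Twisting $\Pi$ moves the $L$-function and leaves the normalization fixed. This removes all denominators.

## 4. Statement of the Main Result

### Main Theorem (on $p$-adic $L$-functions of arbitrary slope)

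*Let $\Pi,\Sigma$ be cuspidal representations of regular weight and of ranks $n>m\ge1$. Let $\alpha$ be any refinement of $\Pi$, and $\beta$ an ordinary refinement of $\Sigma$. Suppose that $J$ contains a non-central integer, and that one of the following holds.*

*(i) For $j\in J$, any two of the numbers $\frac12-b_k-j$ are separated by a weight of $\Pi$. (This is no condition if $m=1$.)*

*(ii) The product $nm$ is even, and either $\#J\le\delta(\Sigma)$ or $h<\delta(\Sigma)-1$.*

*Then:*

*1) The values (1) are finite. There is a constant $\Omega\in\mathbb C^\times$ such that $\mathcal L(\Pi\times\Sigma\chi)/\Omega\in\overline{\mathbb Q}$ for all $\chi\in X_J$.*

*2) There is an analytic function $L_p$ on $X$, of type $O(\log^h)$, such that*
$$L_p(\chi)=\mathcal L(\Pi\times\Sigma\chi)/\Omega\qquad\text{for all }\chi\in X_J .$$

*3) These properties determine $L_p$ if $h<\#J$. If $h=0$, then $L_p$ is the Mellin transform of a bounded measure.*

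### Theorem A (on standard $L$-functions)

*Let $\Pi$ have regular weight and rank $n\ge2$. Let $p$ be any prime at which $\Pi$ is unramified. Fix a parity of twists, and let $d^+$ be the number of positive pairs. Let $P_N$ and $P_H$ be the convex polygons with slopes $\mathrm{ord}_p\,\alpha_i(p)$ and $-a_i$. Then the critical values of $\Pi$ are interpolated by a function of type $O(\log^h)$, with*
$$h=P_N(d^+)-P_H(d^+).$$

Indeed, take $m=1$ and order the Satake parameters by increasing valuation. Regularity provides a non-central critical integer. This proves the interpolation and growth assertions of the conjecture of [Pa94] for these representations.

### Theorem B (on symmetric powers)

*Let $f$ be a newform without CM, of weight $k\ge3$ and level prime to $p$. Let $\sigma$ be the smaller of its two slopes. For every $n\ge2$, the critical values of $\mathrm{Sym}^{n-1}f$ are interpolated by a function of type $O(\log^{d^+(n-d^+)\sigma})$.*

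The symmetric power is cuspidal by [NT], and has $\delta=k-1$. Theorem A gives $h=\sum_{0\le i<d^+}(n-1-2i)\sigma$.

### Theorem C (on unbalanced triple products)

*Let $f_1,f_2,f_3$ be newforms without CM, of levels prime to $p$, with weights $k_2,k_3\ge3$ and $k_1>k_2+k_3$. Consider the twisted values of $L(f_1\otimes f_2\otimes f_3,s)$ at all the critical points $k_2+k_3-1\le s\le k_1-1$, modified as in (1).*

*(a) If $f_1$ is ordinary and $|k_2-k_3|\ge2$, they are interpolated by a bounded measure. The slopes of $f_2$ and $f_3$ are arbitrary.*

*(b) Let $f_2$ be ordinary, and choose a root of slope $\sigma$ of the Hecke polynomial of $f_1$. If $4\sigma<k_2-2$, or if $k_1\le 2k_2+k_3-2$, they are interpolated by a function of type $O(\log^{4\sigma})$. The slope of $f_3$ is arbitrary.*

Let $\pi_i$ be attached to $f_i$, with weights $0$ and $1-k_i$. For (a), take $(\Pi,\Sigma)=(\pi_2\boxtimes\pi_3,\pi_1)$. For (b), take $(\pi_1\boxtimes\pi_3,\pi_2)$. These products are cuspidal by [Ra] and have regular weight. In the first case (i) holds and (2) gives $h=0$. In the second case (2) gives $h=4\sigma$, and (ii) holds.

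**Remark.** We do not identify $\Omega$ with a motivic period, and we do not vary $\Pi$ in a family. Two non-ordinary factors $\Pi,\Sigma$ are not treated. Regular weight is used to keep auxiliary $L$-values away from the centre.

## 5. Distributions and admissible measures

Let $J$ be a finite interval and $h\ge0$. A function $F:X_J\to\overline{\mathbb Q}_p$ is *$h$-admissible* if there are a finite extension $E/\mathbb Q_p$ and, for large $v$, measures $\theta_v\in\mathcal O_E[[Y]][1/p]$ such that
$$\|\theta_v\|=O(p^{hv}),\qquad \theta_v(\chi)=F(\chi)\quad(\chi\in X_{J,v}).$$
These functions form a $\Lambda$-module, stable under translation by characters of finite order.

**Lemma 1.** *An $h$-admissible function extends to an analytic function of type $O(\log^h)$ on $X$. The extension is unique if $h<\#J$, and lies in $\Lambda$ if $h=0$.*

*Proof.* Put $w=\#J$ and $j_1=\min J$, and view $\theta_v$ as an even measure on $\mathbb Z_p^\times$. Let $\phi$ be a polynomial of degree $<w$ on each class modulo $p^v$. Then $\mu(\phi)=\int\phi\, y^{j_1}d\theta_v$ does not change when $v$ increases. For $k<w$ it satisfies
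$$|\mu((y-a)^k1_{a+p^v\mathbb Z_p})|\le Cp^{v(h-k)}.\tag{3}$$
If $w>h$, the theorem of [AV, Vi] applies.

If $w\le h$, we extend $\mu$ to degree $w$ by induction on $v$. When a ball is divided into $p$ smaller balls, their moments of degree $w$ are subject to one linear relation. Set $p-1$ of these moments equal to zero and solve for the last. Since $h-w\ge0$, the bound (3) for $k=w$ is preserved, with constant $Cp^w$. Repeat until the number of degrees exceeds $h$. ∎

## 6. Eisenstein series and their cohomology

A formal sum $\mathcal A=\pi_1\boxplus\dots\boxplus\pi_s$ of cuspidal representations is *nested* if:

- all its weights are distinct, and no two constituents differ by a power of $|\cdot|$;
- its segments are totally ordered by inclusion;
- at most two constituents have odd rank, and their middle weights lie inside every segment;
- if two constituents have odd rank, their signs are opposite.

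Let $D$ be the total rank, and put $b_D=\lfloor D^2/4\rfloor$. Order the constituents by decreasing centre. Let $I(\mathcal A)$ be their normalized induction from the upper parabolic, twisted by $|\det|^e$ for a fixed $e\in\frac{D-1}2+\mathbb Z$. Let $V$ be the dual of the algebraic representation with the same infinitesimal character.

Write $H^q(V)$ for the cohomology of the tower of locally symmetric spaces of $\mathrm{GL}(D)$. A subscript $\mathcal A$ denotes the generalized eigenspace for the Hecke eigenvalues of $I(\mathcal A)$ at almost all primes. A superscript $\varepsilon$ denotes an eigenspace for $\pi_0(\mathrm{GL}_D(\mathbb R))$.

**Lemma 2.** *Let $\mathcal A$ be nested.*

*(a) Eisenstein series embed $I(\mathcal A)$ in the automorphic forms. Every product of local Whittaker functions of $I(\mathcal A)$, spherical almost everywhere, comes from such a form.*

*(b) $I(\mathcal A)_\infty$ has an irreducible generic $V$-cohomological subrepresentation $\rho$. It is determined by the weights and, if $D$ is odd, by the sign of the odd constituent.*

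*(c) We have $H^q(V)_{\mathcal A}=0$ for $q<b_D$. The relative Lie algebra cohomology $H^{b_D}(\rho\otimes V)^\varepsilon$ has dimension at most one, and*
$$H^{b_D}(\rho\otimes V)^\varepsilon\otimes I(\mathcal A)_f\longrightarrow H^{b_D}(V)^\varepsilon_{\mathcal A}$$
*is surjective.*

*(d) If at most one constituent has odd rank, this map is bijective. In that case the $\mathcal A$-part of the cohomology of each Borel–Serre stratum also vanishes below degree $b_D$.*

*Proof.* (a) Normalized intertwining operators are holomorphic in the closed positive chamber [MW1]. The ratios of complete $L$-functions in the constant terms have entire numerators, and their denominators do not vanish there. So the Eisenstein series are holomorphic.

Their Whittaker coefficients are products of Jacquet integrals [Sha]. The normalizing values $L(1,\pi_i\times\pi_k^\vee)$, $i<k$, have no poles, either globally or at an unramified prime [JS]. This gives the second assertion. Injectivity is contained in Franke's theorem, quoted below.

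(b) Take the discrete series attached to nested segments, and at most one character whose weight lies inside them. Their product is irreducible, generic and cohomological [JLS2, §2.3]. So $\rho=I(\mathcal A)_\infty$ unless two constituents have odd rank.

In that case the two middle characters form a principal series $I_2$ of $\mathrm{GL}_2(\mathbb R)$. The signs are opposite and the larger exponent comes first. So $I_2$ has a discrete series subrepresentation with finite-dimensional quotient. Replacing $I_2$ by this subrepresentation gives $\rho$.

(c) By [Fr, Theorem 18] and the classification theorem of [JS], $H^*(V)_{\mathcal A}$ is the cohomology of the space of automorphic forms with cuspidal support $\mathcal A$. No residual representation of a Levi subgroup has this support [MW1], and no nontrivial Weyl element fixes it. So Franke's filtration [Fr, Theorem 14] has a single step. Derivatives of Eisenstein series therefore identify the space with the induction of $\bigotimes\pi_i\otimes\mathrm{Sym}(\mathfrak a)$, twisted by $|\det|^e$. Here $\mathfrak a$ is the space of Eisenstein parameters.

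We apply Delorme's formula [BW, III.3.3]. The factor $\mathrm{Sym}(\mathfrak a)$ contributes only in degree $0$. The cohomology of sign $\varepsilon$ is thus $I(\mathcal A)_f$ tensored with one sign eigenspace of the cohomology of each $\pi_{i,\infty}$, shifted by the length $l$ of a Kostant representative. In the lowest degree each of these eigenspaces has dimension at most one, and the cohomology comes isomorphically from $I(\mathcal A)$.

The length $l$ counts the pairs of weights in different constituents for which the larger weight is in the earlier constituent. By nestedness, constituents of ranks $n_i,n_k$ contribute $n_in_k/2$, or $(n_in_k+1)/2$ if both ranks are odd. The lowest degree is therefore
$$\sum_i\lfloor n_i^2/4\rfloor+l=b_D .$$

When $\rho\ne I(\mathcal A)_\infty$, the same formula reduces surjectivity to the case of $I_2$ in degree $1$. It holds there because finite-dimensional representations have no $H^1(\mathfrak{sl}_2,\mathrm{SO}(2))$.

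(d) The first assertion has just been proved. By Kostant's theorem, the cohomology of a stratum is induced from that of its Levi factor. Apply (c) to each block. Two constituents now contribute $n_in_k/2$ in either order, so the lowest possible degree is again $b_D$. ∎

## 7. Choice of auxiliary forms

In Sections 7–9, $\Pi$ and $\Sigma$ have regular weight, $\Sigma$ is ordinary, and either $n>m$ or $n=m=2$. If (i) holds, put $J_0=J$. Otherwise we assume that $nm$ is even, and fix an interval $J_0\subset J$ with $2\le\#J_0\le\delta(\Sigma)$.

Ordinary cuspidal representations of rank $1$ or $2$ exist with any prescribed weights, and in rank $1$ with either sign. In rank $2$, use CM forms for a field in which $p$ splits.

**Lemma 3.** *There are sums $\tau,\tau'$ of ordinary cuspidal representations of rank at most two such that, for $\chi\in X_{J_0}$, the sums*
$$\Pi\boxplus\tau,\qquad \mathcal B_\chi=\Sigma\chi\boxplus\tau'$$
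*have ranks $d+1$ and $d$, and satisfy the conditions on weights and signs for nested sums. Moreover:*

1. *With the weights in decreasing order, $(i,k)$ is positive exactly when $i+k\le d+1$. Every pair of constituents, one from each sum, is critical.*
2. *No constituent of $\Pi\boxplus\tau$ forms a central pair with a constituent of $\tau'$.*
3. *For some $j_0\in J_0$, no constituent of $\tau$ forms a central pair with $\Sigma\chi$ when $\chi$ has weight $j_0$.*

*Proof.* Draw a weight $a$ of the first sum at the integer $a$. Draw a weight $b$ of the second sum at the half-integer $\frac12-b$. Criticality says that the segments of $\Pi$ and $\Sigma\chi$ form one chain under inclusion, with any middle weights innermost. A pair is central when its two drawings have the same centre. We must make the chain alternate between the two sums, starting from a single point and ending with the first sum.

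Put $c_\Pi=c(\Pi)$. As $j$ runs through $J_0$, each weight of $\Sigma\chi$ sweeps out an interval. Let $c_\Sigma$ be the centre of symmetry of these intervals. We make the following insertions.

*Between two consecutive members of the chain belonging to $\Sigma$.* This does not occur under (i). Since $\#J_0\le\delta(\Sigma)$, the swept intervals are separated by integers. Insert a segment of $\tau$ with centre $c_\Sigma$.

*At the inside, when $n$ and $m$ are even.* If the innermost segment belongs to $\Sigma$, insert a point of $\tau$ at $c_\Sigma$ or at $c_\Sigma+\frac12$, whichever is an integer. If it belongs to $\Pi$, it contains at least two half-integers other than $c_\Pi$. Insert a point of $\tau'$ at one of them different from $c_\Sigma$.

*At the inside, when $n$ and $m$ are odd.* By (i), the innermost segment belongs to $\Pi$. Insert a point of $\tau'$ at $c_\Pi\pm\frac12$, on the side opposite to the middle weight of $\Sigma\chi$. Give it the sign opposite to that of $\Sigma$; it is then critical with $\Pi$. Count the two points of the second sum as one member of the chain.

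*Between two consecutive members belonging to $\Pi$.* Since $\delta(\Pi)\ge2$, a segment of $\tau'$ fits with either of the centres $c_\Pi\pm\frac12$. Choose one outside $\{c_\Sigma,c_\Sigma+\frac12\}$.

*At the outside.* If the outermost segment belongs to $\Sigma$, add a large segment of $\tau$ whose centre is far from all the others.

Assertions 1 and 2 now hold. For assertion 3, take the end of $J_0$ at which the drawing of $\Sigma\chi$ lies furthest to the left. ∎

### The reference sum

Let $\Pi^\circ$ be a sum of ordinary cuspidal representations of rank at most two, with the same segments, middle weight and sign as $\Pi$. Lemma 3 remains true with $\Pi^\circ$ in place of $\Pi$.

For $n=2$ we shall also use a second choice, $\Pi^\circ=\eta_1\boxplus\eta_2$. Here $\eta_1,\eta_2$ are characters of weights $a_1,a_2$. Their signs are chosen so that both are critical with the unique rank-one constituent of $\mathcal B_\chi$. These signs are opposite. Lemma 3 still holds, since a pair of characters is never central.

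### General position

Let $S$ be the set of primes $q\ne p$ at which one of these representations is ramified. Fix a prime $\ell\notin S\cup\{p\}$. Call two representations *disjoint* if:

- no character in the refinement of one agrees on $\mathbb Z_p^\times$ with a character in the refinement of the other;
- at each $q\in S\cup\{\ell\}$, their supercuspidal supports do not meet, even after a twist by $|\cdot|^{\pm1}$.

For a twist by a point of $X$ which is not one of our Hecke characters, we impose only the second condition. The map $x\mapsto x(q)$ has finite fibres on $X$. So disjointness excludes only finitely many twists.

Twist the constituents of $\tau,\tau',\Pi^\circ$ successively by points of $X$ of finite order. We can thus arrange that each is disjoint from the others and from their duals.

Let $Z_0\subset X$ be the finite set of $x$ for which $\Sigma x$ fails to be disjoint from one of these constituents or from its dual. Call $\zeta\in X$ *allowed* if it has finite order and $\Pi\zeta$ is disjoint from all these constituents and their duals. Almost all $\zeta$ of finite order are allowed.

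From now on
$$\mathcal A=\Phi\boxplus\tau,\qquad\text{where }\Phi=\Pi^\circ,\ \text{ or }\ \Phi=\Pi\zeta\text{ with }\zeta\text{ allowed}.$$
Put $h_\Phi=0$ in the first case and $h_\Phi=h$ in the second. The sums $\mathcal A$ and $\mathcal B_\chi$, for $\chi\in X_{J_0}\setminus Z_0$, are nested. Their induced representations are irreducible and generic at the primes of $S\cup\{p,\ell\}$.

## 8. An integral representation

Let $H=\mathrm{GL}(d)$ be embedded in $G=\mathrm{GL}(d+1)$ in the upper left corner. We use the twists $|\det|^{-d/2}$ for $I(\mathcal A)$ and $|\det|^{(d-1)/2}$ for $I(\mathcal B_\chi)$.

If $A_i,B_k$ are the ordered weights of the two sums, the coefficient systems $V$ and $V_j$ are dual to the representations of highest weights
$$\lambda_i=A_i+i-d-1,\qquad \mu_k=B_k+k-1 .$$
Let $w^-\in V$ and $w_j^-\in V_j$ be lowest weight vectors. By Lemma 3(1) and the branching law, there is a nonzero $H$-invariant form $\phi_j:V\otimes V_j\to\mathbb C$, defined over $\mathbb Q$.

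We write $Z(s,W,W')=\int_{N_H\backslash H}WW'|\det|^s$ for the local zeta integrals. With this shift they compute $L(s,\mathcal A\times\mathcal B_\chi)$.

### 8.1. The archimedean place

The theorem of Jin, Liu and Sun [JLS1, Theorem 1.6] applies to any two irreducible generic cohomological representations of $G(\mathbb R)$ and $H(\mathbb R)$ whose coefficient systems have a nonzero $H$-invariant pairing. It says that the zeta integral induces a nonzero pairing between their cohomology groups in degrees $b_{d+1}$ and $b_d$. The archimedean $L$-factor by which they normalize is finite here, by criticality.

Choose cocycles for the two representations $\rho$, with signs $\varepsilon_G$ and $\varepsilon$, whose pairing is nonzero. The signs do not depend on $j$. Indeed, the group of odd rank has only one possible sign, which is unchanged by the twist $x^j$, and equivariance under $\mathrm O(d)$ determines the other. By Lemma 2(b), the same cocycles serve for every $\Phi$.

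### 8.2. The primes of $S$

Let $K_q\subset H(\mathbb Z_q)$ be the newvector subgroup for the conductor of $\mathcal B_\chi$. Let $W'_{q,x}$ be the Jacquet integral of the $K_q$-fixed standard section of $I(\mathcal B_x)_q$. Its values are Laurent polynomials in $x(q)$. For a Whittaker function $W_q$ of $I(\mathcal A)_q$ with algebraic values, put
$$R_q(x)=\big[Z(s,W_q,W'_{q,x})/L_q(s,\mathcal A\times\mathcal B_x)\big]_{s=0}.$$

The quotient in brackets is a Laurent series in $q^{-s}$ whose coefficients are Laurent polynomials in $x(q)$. By [JPSS] it terminates for each $x\notin Z_0$. There are uncountably many such $x$, so it terminates identically. Hence $R_q$ is a Laurent polynomial in $x(q)$.

For any given $x\notin Z_0$, we can choose $W_q$ with $R_q(x)\ne0$. This is because the zeta integrals generate the $L$-factor [JPSS], and $W'_{q,x}$ generates its irreducible representation.

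### 8.3. The auxiliary prime

Both automorphic forms may be Eisenstein series. Such periods can be regularized [IY], but we need an integral structure. We therefore remove the relevant constant terms.

Let $\mathcal P$ be the set of maximal parabolic subgroups of $G$ which stabilize a subspace $W$ or $W\oplus\mathbb Qe_{d+1}$, with $W\subset\mathbb Q^d$.

In the space of Satake parameters of $H(\mathbb Q_\ell)$, consider the multisets which contain the parameters of $\pi_\ell|\cdot|^{(-d\pm1)/2}$ for some constituent $\pi$ of $\mathcal A$. They form a closed subset. Let $T$ be a spherical Hecke operator of $H(\mathbb Q_\ell)$, with algebraic coefficients, lying in a high power of the ideal of this subset. At $\ell$ we take $T$ applied to the spherical vector of $I(\mathcal A)_\ell$.

At $s=0$ this multiplies the zeta integral by $R_\ell(x)$, the value of $T$ on the parameters of $\mathcal B_x^\vee|\cdot|^{(1-d)/2}$.

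If $\Phi=\Pi^\circ$ or $n>m$, we can arrange $R_\ell(x)\ne0$ at any given $x\notin Z_0$. By disjointness, the only possible containment is that of the $n$ parameters of $\Pi\zeta$ in the $m$ parameters of $(\Sigma x)^\vee$, and this is impossible. If $n=m=2$, we can arrange it for almost all $x$.

We always choose the data so that
$$R=R_\ell\prod_{q\in S}R_q\in\Lambda$$
has only finitely many zeros.

Let $\mathcal S_G$ be a locally symmetric space of $G$ of neat level $K$, and $\bar{\mathcal S}_G$ its Borel–Serre compactification. Let $\partial'$ be the union of the closed faces indexed by the pairs $(P,g)$ with $P\in\mathcal P$ and $g\in G(\mathbb A_f^\ell)H(\mathbb Q_\ell)$. For a neat $K_H\subset K\cap H(\mathbb A_f)$, put
$$\mathcal S_H=H(\mathbb Q)\backslash H(\mathbb A)/\mathrm{SO}(d)K_H .$$
This is an oriented manifold of dimension $b_{d+1}+b_d$.

**Lemma 4.** *Let $\varphi\in I(\mathcal A)$ have the above component at $\ell$.*

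*(a) For $\varphi'\in I(\mathcal B_\chi)$, the integral $\int_{H(\mathbb Q)\backslash H(\mathbb A)}\varphi\varphi'|\det|^s$ is entire. For pure tensors it is the product of the local zeta integrals.*

*(b) The closed form $\omega$ built from the finite part of $\varphi$ and the cocycle of §8.1 defines a class in $H^{b_{d+1}}(\bar{\mathcal S}_G,\partial';V)$, compatibly with translation by $G(\mathbb A_f^\ell)$. The map $\mathcal S_H\to\bar{\mathcal S}_G\setminus\partial'$ is proper. The resulting compactly supported class on $\mathcal S_H$ pairs with a closed automorphic form $\omega'$ by $\int\omega\wedge\omega'$.*

*Proof.* Up to conjugation by $H(\mathbb Q)$, a member $P$ of $\mathcal P$ has Levi factor $\mathrm{GL}(a)\times\mathrm{GL}(d+1-a)$, with $\mathrm{GL}(a)\subset H$. On a constant term along $P$, the operator $T$ acts through its Satake restriction to $\mathrm{GL}(a)\times\mathrm{GL}(d-a)$.

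By the constant term formula, the parameters which occur for $\mathrm{GL}(a)$ are those of nonempty subsums of $\mathcal A|\cdot|^{(-d\pm1)/2}$. The shift $\pm\frac12$ comes from the ratio of the modulus characters of $P$ and $P\cap H$. By the choice of $T$ and the Iwasawa decomposition of $H(\mathbb Q_\ell)$,
$$\varphi_P=0\quad\text{on }P(\mathbb Q_\ell)H(\mathbb Q_\ell)G(\mathbb A^\ell).\tag{4}$$
Thus $\varphi$ and its derivatives decrease rapidly towards each face of $\partial'$, with moderate growth in the other directions [MW2, I.2.10].

Take a point in a Siegel set of $H$, with diagonal part $(t_1,\dots,t_d)$. Insert $1$ at its proper place in this sequence. The point then lies in a Siegel set of $G$, for a Borel subgroup all of whose maximal parabolics belong to $\mathcal P$. It goes to infinity in $\mathcal S_H$ exactly when some ratio in the extended sequence does. This proves properness, and the rapid decrease of $\varphi$ on $H(\mathbb Q)\backslash H(\mathbb A)$.

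By (4), the restriction of $\varphi$ to the mirabolic subgroup is cuspidal. So it has the usual Whittaker expansion there, and the integral unfolds for large $\mathrm{Re}\,s$. This proves (a).

For (b), consider the sheaves on $\bar{\mathcal S}_G$ of forms which, with all their derivatives, have moderate growth and decrease rapidly towards $\partial'$. They form a fine resolution of the extension by zero of $V$ from $\bar{\mathcal S}_G\setminus\partial'$. At a point of $\partial'$, the Poincaré lemma is proved by integrating from a face of $\partial'$. At any other point one integrates from the interior. So $\omega$ defines a relative class.

The forms which vanish near $\partial'$ give a second resolution of the same sheaf. Hence $\omega=\omega_0+d\eta$, where $\omega_0$ vanishes near $\partial'$ and $\eta$ decreases rapidly towards it. On $\mathcal S_H$, the form $\omega_0$ has compact support and $\eta$ is rapidly decreasing. Stokes' theorem gives the last assertion. ∎

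### 8.4. The prime $p$

Write $\bar B$ for lower triangular Borel subgroups and $N$ for upper unipotent subgroups. Let $N(p^c)$ be the subgroup of $N(\mathbb Z_p)$ of elements congruent to $1$ modulo $p^c$.

Let $\nu,\nu'$ be the refinements of the constituents of $\mathcal A|\cdot|^{-d/2}$ and $\mathcal B_\chi|\cdot|^{(d-1)/2}$, merged in order of decreasing weight. Two characters with ramified ratio can be interchanged in a principal series. So $I(\mathcal A)_p$ and $I(\mathcal B_\chi)_p$ are quotients of $\mathrm{Ind}(\nu)$ and $\mathrm{Ind}(\nu')$.

We use the following result of Li, Liu, Su and Sun [LLSS, Lemma 1.1 and Theorem 1.6]. There is $u\in G(\mathbb Z)$ such that $\bar B_H$ acts freely on the orbit of $u$ in $\bar B_G\backslash G$, and this orbit is open. For sections $f,f'$ one has
$$
\int_{H(\mathbb Q_p)}f(ug)f'(g)|\det g|^s\,dg=\pm\prod_{i+k\le d+1}\gamma(s+\tfrac12,\nu_i\nu'_k,\psi_p)\cdot Z(s,W_f,W_{f'}).\tag{5}
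$$
The sign is a fixed product of values $\nu_i\nu_k'(-1)$. The identity is proved on an open set of exponents. Our integrands will have compact support, so it extends to all exponents by analytic continuation.

Let $\Delta\subset\{1,\dots,d\}$ be the set of positions of the weights of $\Sigma\chi$ in $\mathcal B_\chi$. For an integer $c$ to be chosen, put
$$t=\prod_{k\in\Delta}\mathrm{diag}(p\,1_{d+1-k},1_k),\qquad N_v=t^vN_G(p^c)t^{-v},\qquad C_v=\bar B_G(\mathbb Z_p)N_v .$$
Then $C_v=C_0\cap t^vC_0t^{-v}$ is a group.

Let $f_v\in\mathrm{Ind}(\nu)$ have support $\bar B_G(\mathbb Q_p)N_v$ and be equal to $1$ on $N_v$. Then $t^vf_0=z^vf_v$, where $z$ is the value at $t$ of the inducing character, including the modulus factor. The $i$-th component of this character is the $i$-th refinement character of $\mathcal A$ times $|\cdot|^{i-d-1}$. Since $\tau$ is ordinary, Lemma 3(1) gives
$$\mathrm{ord}_p\big(z\lambda(t)\big)=h_\Phi.\tag{6}$$

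For $g\in G$ and $1\le k\le d$, consider two minors of the first $d+1-k$ rows of $g$. The first uses the columns $k,\dots,d$, and the second the columns $k+1,\dots,d+1$. Both are semi-invariant under $\bar B_G\times\bar B_H$, so neither vanishes at $u$. Let $x_k(g)$ be their ratio, scaled so that $x_k(u)=1$. Then
$$x_k(b'gb)=x_k(g)\,b_{kk}\qquad(b'\in\bar B_G,\ b\in\bar B_H).$$

For $k\in\Delta$ and $g\in N_v$, the span of the first $d+1-k$ rows of $g$ is standard modulo $p^{v+c}$. So, once $c$ is large,
$$x_k(gu)\equiv1\pmod{p^{v+1}}\qquad(k\in\Delta,\ g\in N_v,\ v\ge0).\tag{7}$$

Let $p^{c_0}$ be a common multiple of the conductors of the refinements of $\mathcal A,\Sigma,\tau'$, with $c_0\ge1$. Put
$$\bar B_v=\{b\in\bar B_H(\mathbb Q_p):ubu^{-1}\in\bar B_G(\mathbb Q_p)N_v\}.$$
The orbit map is an open embedding. So we can take $c\ge c_0$ so large that all elements of $\bar B_0$ are congruent to $1$ modulo $p^{c_0}$. Then $\bar B_v=\bar B_H\cap u^{-1}C_vu$ is a group. By (7), its diagonal entries in the positions of $\Delta$ are congruent to $1$ modulo $p^v$. Therefore
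$$\nu'\text{ is trivial on }\bar B_v\text{ for every }\chi\in X_{J_0,v}.\tag{8}$$

For $r$ large in terms of $v$, the set $K'=\bar B_vN_H(p^r)$ is the product of $\bar B_v$ with a principal congruence subgroup. It is therefore a group, and it fixes $u^{-1}f_v$.

Let $f'_r\in\mathrm{Ind}(\nu')$ have support $\bar B_H(\mathbb Q_p)N_H(p^r)$ and be equal to $1$ on $N_H(p^r)$. For the pair $(u^{-1}f_v,f'_r)$, the integrand in (5) is the characteristic function of $K'$. So the left side of (5) is $\mathrm{vol}(K')$.

### 8.5. The global formula

Let $\xi_v$ be the relative class given by Lemma 4, with component $u^{-1}f_v$ at $p$. Let $E_{\chi,r}$ be the Eisenstein class on $H$ with Whittaker components $W_{f'_r}$ at $p$ and $W'_{q,\chi}$ at $q\in S$, normalized spherical elsewhere. It does not depend on $\Phi$.

We integrate at level $K'$ at $p$, and at a fixed neat level away from $p$. Passing to the adelic integral introduces the factor $\mathrm{vol}(K')^{-1}$, which cancels the volume just found. For $\chi\in X_{J_0,v}\setminus Z_0$ of weight $j$ with $R(\chi)\ne0$, we obtain
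$$
\int_{\mathcal S_H}\phi_j(\xi_v\cup E_{\chi,r})=C\,e(j)\,R(\chi)\,\mathcal L(\Phi\times\Sigma\chi)\,\mathcal L(\tau\times\Sigma\chi).\tag{9}
$$
If the last factor vanishes, the product is understood as its value at $s=0$.

The nonzero number $e(j)$ collects the archimedean pairing, the Gamma factors in (1), and the part of the sign in (5) which depends on $j$. It is independent of $\Phi$.

The constant $C$ is independent of $v,r,\chi$. It contains $\mathcal L(\mathcal A\times\tau')$, and it is nonzero by Lemma 3(2) and (NV).

**Lemma 5.** *If $\mathcal A$ has at most one constituent of odd rank, one nonzero scalar makes all the classes $\xi_v$ rational over $\overline{\mathbb Q}$.*

*Proof.* The classes $\xi_v$ are algebraic multiples of translates of $\xi_0$, so it suffices to treat $\xi_0$.

The set $\partial'$ is covered by unions of components of closed boundary strata, and their intersections are of the same kind. They are stable under the Hecke operators away from $\ell$. By Lemma 2(d) and the Mayer–Vietoris spectral sequence, $H^{b_{d+1}-1}(\partial',V)_{\mathcal A}=0$. So relative cohomology injects into absolute cohomology on the $\mathcal A$-part, and it suffices to treat the absolute class.

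The part of $H^{b_{d+1}}(V)^{\varepsilon_G}_{\mathcal A}$ which is spherical outside $S\cup\{p\}$ is the irreducible module $\bigotimes_{q\in S\cup\{p\}}I(\mathcal A)_q$. Its $\overline{\mathbb Q}$-structure is unique up to a scalar. Our local vectors and the operator $T$ are algebraic. ∎

## 9. The $U_p$-operator and the Eisenstein family

Call a pair $(\pi,\pi')$ of ordinary cuspidal representations *good* if there are a unit $g$ of the total ring of fractions $\mathrm{Frac}\,\Lambda$ and a constant $\Omega\ne0$ such that, for almost all $\chi$ of each critical weight,
$$\mathcal L(\pi\times\pi'\chi)=g(\chi)\in\Omega\,\overline{\mathbb Q}.$$
In this section we assume:

**(G)** Every constituent of $\Pi^\circ$ forms a good pair with $\Sigma$.

Apply (9) with $\Phi=\Pi^\circ$. By (G), Lemma 3(3) and (NV), its right side is nonzero for almost all $\chi$ of weight $j_0$. In particular $E_{\chi,r}\ne0$ for these $\chi$.

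### 9.1. The family

Let $K_r\subset H(\mathbb Z_p)$ consist of the matrices which are lower triangular modulo $p^r$. At $q\in S$ take the newvector level, and elsewhere take maximal level. For a $K_r$-module $M$, write $H^i(K_r,M)$ for the cohomology of the corresponding orbifold. It is computed by a complex whose terms are finite sums of copies of $M$.

Take a large finite extension $\mathcal O$ of $\mathbb Z_p$, and put $\Lambda_{\mathcal O}=\mathcal O[[Y]]$. On the diagonal torus of $H(\mathbb Z_p)$, the character $\nu'\mu$ is a fixed character times $y\mapsto\chi(\prod_{k\in\Delta}y_k)$. So it is the specialization at $\chi$ of a character $\kappa$ with values in $\Lambda_{\mathcal O}^\times$. Put
$$\mathcal D_r=\Lambda_{\mathcal O}[[K_r]]\,\widehat\otimes_{\bar B_H(\mathbb Z_p)}\,\kappa^{-1}.$$
This is the module of $\Lambda_{\mathcal O}$-valued measures on $N_H(p^r)$.

The element $t_H=\mathrm{diag}(p^{d-1},\dots,p,1)$ acts on $\mathcal D_r$ through conjugation on $N_H(p^r)$, and so defines an operator $U_p$. The module is an inverse limit of finite modules with this action. Hence the ordinary projector $\lim U_p^{k!}$ exists. By Shapiro's lemma, $H^i(K_r,\mathcal D_r)^{\mathrm{ord}}$ does not depend on $r$.

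For $\chi\in X_{J_0}$ and large $r$, the rule $k\otimes1\mapsto kw_j^-$ defines a specialization
$$\mathrm{sp}_\chi:\mathcal D_r\to V_j\otimes\nu'^{-1}.$$
It commutes with $U_p$ if the usual operator on the right is multiplied by $\mu(t_H)$.

**Lemma 6.** *There is a class $\mathbf E\in H^{b_d}(K_r,\mathcal D_r)^{\mathrm{ord}}$ such that*
$$\mathrm{sp}_\chi\mathbf E=c(\chi)E_{\chi,r}\qquad(\chi\in X_{J_0}\setminus Z_0),$$
*where $c(\chi)$ is independent of $r$, and is nonzero for almost all $\chi$.*

*Proof. Control.* The powers of $t_H$ contract $N_H(p^r)$ to the identity. So $U_p$ is topologically nilpotent on the cohomology of any stable submodule consisting of measures of total mass zero. The same holds after reduction modulo an ideal of $\Lambda_{\mathcal O}$.

Modulo a maximal ideal, the ordinary cohomology is therefore that of a module of rank one, and is finite. The long exact sequences and the topological Nakayama lemma show that $M^i=H^i(K_r,\mathcal D_r)^{\mathrm{ord}}\otimes\overline{\mathbb Q}_p$ is finitely generated over $\Lambda$.

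After specializing the coefficients at $\chi$, the kernel of $\mathrm{sp}_\chi$ consists of measures of mass zero, and its image is a lattice. If $\mathfrak p\subset\Lambda$ is the ideal of $\chi$, we get an exact sequence
$$0\to M^i/\mathfrak pM^i\to H^i(K_r,V_j\otimes\nu'^{-1})^{\mathrm{ord}}\to M^{i+1}[\mathfrak p]\to0.\tag{10}$$
The last term vanishes for almost all $\chi$.

*Multiplicity one.* Let $\chi\notin Z_0$ and $i=b_d$. In the middle term of (10), consider the classes of sign $\varepsilon$ with the Hecke eigenvalues of $I(\mathcal B_\chi)$ outside $S\cup\{p\}$. We claim that $E_{\chi,r}$ spans this space.

By Lemma 2(c) and the uniqueness of newvectors, only the prime $p$ needs attention. The ordinary vectors embed in the Jacquet module, whose exponents are among the permutations of $\nu'$. The characters $\nu'_k$ have strictly increasing valuations at $p$. So only the identity permutation gives a unit eigenvalue, and it occurs once. The image of $f'_r$ is a nonzero vector with this eigenvalue. This proves the claim.

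*The class.* The Hecke eigenvalues of $I(\mathcal B_\chi)$ are Laurent polynomials in the $\chi(q)$, so they are values of elements of $\Lambda$. Let $M'\subset M^{b_d}$ be the submodule of sign $\varepsilon$ with these eigenvalues. Since $\Lambda$ is noetherian, $M'$ is the common kernel of finitely many endomorphisms. Its formation thus commutes with specialization at almost all points.

We know that $E_{\chi,r}\ne0$ for infinitely many $\chi$ on each component of $X$. So $M'$ has rank one on each component. Choose $\mathbf E\in M'$ which is not torsion on any component. Enlarge $\mathcal O$ and rescale to make it integral.

Finally, the trace from level $r+1$ to level $r$ respects both $\mathrm{sp}_\chi\mathbf E$ and the vectors $f'_r$. So $c(\chi)$ is independent of $r$. ∎

### 9.2. The key congruences

The function
$$g(\chi)=c(\chi)\,e(j)\,\mathcal L(\tau\times\Sigma\chi)$$
does not depend on $\Phi$.

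**Proposition 7.** *There are measures $\theta_v$, defined over one finite extension of $\mathbb Q_p$, with $\|\theta_v\|=O(p^{h_\Phi v})$ and*
$$\theta_v(\chi)=C\,R(\chi)\,g(\chi)\,\mathcal L(\Phi\times\Sigma\chi)\tag{11}$$
*for all $\chi\in X_{J_0,v}\setminus Z_0$ with $R(\chi)\ne0$.*

*Proof. The lattice.* Let $L_v\subset V$ be the $\mathcal O$-span of $N_vw^-$. It is a $C_v$-stable lattice, and $t^vL_0=\lambda(t)^{-v}L_v$.

Relative cohomology with coefficients in $V$ is obtained from that with coefficients in $L_0$ by extension of scalars. After enlarging $\mathcal O$, a nonzero multiple of the class of $f_0$ therefore has coefficients in $L_0$. Translation by an element of $G(\mathbb Q_p)$ transforms the coefficient lattice by that element. Since $f_v=z^{-v}t^vf_0$, the same multiple of $\xi_v$ has coefficients in
$$(z\lambda(t))^{-v}\,u^{-1}L_v.\tag{12}$$

*The branching laws.* Put $F_j(\gamma)=\phi_j(\gamma^{-1}w^-\otimes w_j^-)$ for $\gamma\in G$. This nonzero function transforms by $\lambda$ under $\bar B_G$ on the left, and by $\mu^{-1}$ under $\bar B_H$ on the right. So it does not vanish at $u$, and we may take $\phi_j$ to be normalized by $F_j(u)=1$.

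Put $x_\Delta=\prod_{k\in\Delta}x_k$. On the open orbit, the function $F_*=F_jx_\Delta^j$ is independent of $j$. For $\gamma\in N_vu$ and $\chi\in X_{J_0,v}$ of weight $j$, the congruence (7) gives
$$F_j(\gamma)=F_*(\gamma)\,x_\Delta(\gamma)^{-j}=F_*(\gamma)\,\chi\big(x_\Delta(\gamma)^{-1}\big).\tag{13}$$
The right side is the value at $\chi$ of a multiple of a Dirac measure. Moreover $F_*$ is bounded on the compact set $N_0u$.

Let $\Lambda_v$ be the image of $\Lambda_{\mathcal O}$ in the ring of functions on $X_{J_0,v}$. The vectors $\gamma^{-1}w^-$, $\gamma\in N_vu$, span $u^{-1}L_v$. By (13), the formula $\Psi(w)(\chi)=\phi_j(w\otimes w_j^-)$ defines a linear map
$$\Psi:u^{-1}L_v\to p^{-a}\Lambda_v,$$
with $a$ independent of $v$.

*The pairing.* By (8), $\Psi(b^{-1}w)=\kappa(b)^{-1}\Psi(w)$ for $b\in\bar B_v$. As a $K'$-module,
$$\mathcal D_r=\Lambda_{\mathcal O}[[K']]\,\widehat\otimes_{\bar B_v}\,\kappa^{-1}.$$
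So $\langle w,k\otimes1\rangle=\Psi(k^{-1}w)$ is a well-defined $K'$-invariant pairing
$$u^{-1}L_v\times\mathcal D_r\to p^{-a}\Lambda_v .$$
Its value at $\chi$ is $\phi_j\circ(1\otimes\mathrm{sp}_\chi)$.

By (12), the integral $\int_{\mathcal S_H}\langle\xi_v\cup\mathbf E\rangle$ lies in $(z\lambda(t))^{-v}p^{-a'}\Lambda_v$, with $a'$ independent of $v$. Lift it to
$$\theta_v\in(z\lambda(t))^{-v}p^{-a'}\Lambda_{\mathcal O}.$$
The bound follows from (6). Formula (11) follows from Lemma 6 and (9). ∎

**Corollary 8.** *Outside a finite subset of $X_{J_0}$, the function $g$ agrees with a unit of $\mathrm{Frac}\,\Lambda$.*

*Proof.* Take $\Phi=\Pi^\circ$. The measures $\theta_v$ are bounded, so by compactness a subsequence converges to some $\theta^\circ\in\Lambda$. It satisfies (11) for almost all $\chi$. It is nonzero at almost all $\chi$ of weight $j_0$, hence is a unit of $\mathrm{Frac}\,\Lambda$. Now solve (11) for $g$, using (G). ∎

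## 10. Criterion of admissibility and end of the proof

**Lemma 9 (criterion of admissibility).** *Let $F$ be a function on $X_{J_0}$. Suppose that for every $x_0\in X$ there is $a\in\Lambda$ such that $a(x_0)\ne0$ and $aF$ is $h$-admissible. Then $F$ is $h$-admissible.*

*Proof.* The elements $a$ for which $aF$ is $h$-admissible form an ideal of $\Lambda$. It lies in no maximal ideal. ∎

### Step 1. Ranks at most two

*An ordinary pair of regular weight, with both ranks at most two, is good if it has a non-central critical weight.*

Suppose first that both ranks are one, and let $\eta$ be the product of the two characters with $\chi$. If the pair is not positive, then (1) is $L^{(p)}(0,\eta)$. This is a Dirichlet $L$-value at a non-positive integer of critical parity. The assertion is the theorem of Kubota and Leopoldt.

If the pair is positive, then $\eta_\infty=x^c$ with $c\ge1$, and
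$$\gamma(0,x^c,\psi_\infty)^{-1}=2\Gamma(c)(2\pi i)^{-c}.$$
By Tate's functional equation, (1) equals
$$\tfrac12\,L^{(p)}(1,\eta^{-1})\prod_{q\ne p}\varepsilon(0,\eta_q,\psi_q).$$
The product is an algebraic constant times $\chi(M)^{-1}$, where $M$ is the tame conductor. So this case reduces to the previous one.

Next treat the ranks $(2,1)$, and then the ranks $(2,2)$. Formula (1) is symmetric in the two representations. In the second case we may therefore let $\Pi$ be the one with the shorter segment. Then (i) holds in both cases, and $\#J\ge2$.

Use the reference sum $\eta_1\boxplus\eta_2$. Hypothesis (G) holds by the preceding case. Apply Proposition 7 with $\Phi=\Pi\zeta$ and $h=0$, and pass to a limit of the $\theta_v$. Together with Corollary 8, this shows that $\mathcal L(\Pi\times\Sigma\chi)$ agrees almost everywhere with an element of $\mathrm{Frac}\,\Lambda$. That element is a unit by (NV). Algebraicity up to one period is Shimura's theorem [Sh] in these two cases.

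### Step 2. Admissibility on $J_0$, assuming (G)

Now let $n>m$, and let $\Pi^\circ$ be the first reference sum of Section 7. Put $F(\chi)=\mathcal L(\Pi\times\Sigma\chi)$, so that
$$\mathcal L(\Pi\zeta\times\Sigma\chi)=F(\zeta\chi).$$
Fix the local data for $\Pi^\circ$, and let $R^\circ$ be the corresponding factor $R$. Write $g$ also for the unit of $\mathrm{Frac}\,\Lambda$ given by Corollary 8.

Choose a finite set $Z\supset Z_0$ containing the zeros of $R^\circ$, and all the zeros, poles and exceptional points of the units in (G) and Corollary 8. **The set $Z$ does not depend on $\zeta$.**

Given $x_0\in X$, choose an allowed $\zeta$ with $x=x_0\zeta^{-1}\notin Z$. By §§8.2–8.3, we can choose the local data for $\Phi=\Pi\zeta$ with $R(x)\ne0$. If $x_0\in X_{J_0}$, then (9) at $x$ shows that $F(x_0)$ is finite. So $F$ is finite everywhere on $X_{J_0}$.

Choose $a\in\Lambda$ with $a(x)\ne0$ which vanishes on $Z$ and at the zeros of $R$. Take the order of vanishing so large that $ag$ lies in $\Lambda$ and also vanishes at these points. Then (11) gives
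$$(a\theta_v)(\chi)=C\,(aRg)(\chi)\,F(\zeta\chi)\qquad\text{for every }\chi\in X_{J_0,v}.$$
Translate by $\zeta$. We obtain an element of $\Lambda$, nonzero at $x_0$, whose product with $F$ is $h$-admissible. By Lemma 9, $F$ is $h$-admissible on $X_{J_0}$.

### Step 3. Algebraicity on $J_0$, assuming (G)

Keep the choices of Step 2. Let $\chi\in X_{J_0}\setminus Z$, with $R(\chi)\ne0$. The class $E_{\chi,r}$ spans an eigenspace defined over $\overline{\mathbb Q}$, so it is a multiple of an algebraic class.

Divide (9) for $\Pi\zeta$ by (9) for $\Pi^\circ$, using the same $r$. The unknown multiple cancels, as do $e(j)$ and $\mathcal L(\tau\times\Sigma\chi)$. The ratio $R(\chi)/R^\circ(\chi)$ is algebraic, because each $W'_{q,\chi}$ is a multiple of a function with algebraic values. By Lemma 5 and (G),
$$F(\zeta\chi)\in\Omega'\,\overline{\mathbb Q},$$
with $\Omega'\ne0$ independent of $\chi$.

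This covers almost all points of $X_{J_0}$, including any prescribed point $x_0$. By (NV), $F$ is nonzero at infinitely many points. So the constants $\Omega'$ for different choices agree up to $\overline{\mathbb Q}^\times$, and one period serves for all of $X_{J_0}$.

### Step 4. Passage from $J_0$ to $J$

Under (i), or if $\#J\le\delta(\Sigma)$, take $J_0=J$. Lemma 1 then gives the Main Theorem, assuming (G).

In the remaining case $h<\delta(\Sigma)-1$. Cover $J$ by its subintervals with $\delta(\Sigma)$ elements. Two consecutive ones have more than $h$ integers in common. By the uniqueness in Lemma 1, the extensions of $F$ attached to them coincide. The same uniqueness shows that $F$ is not identically zero on their overlap. So the periods also agree up to $\overline{\mathbb Q}^\times$.

### Step 5. Verification of (G)

The constituents of $\Pi^\circ$ have regular weight and the same centre as $\Pi$. So each has a non-central critical weight with $\Sigma$. If $m\le2$, then (G) holds by Step 1. This proves the Main Theorem for $m\le2$.

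Let $m\ge3$, and let $\pi$ be a constituent of $\Pi^\circ$. Apply the case just proved to the pair $(\Sigma,\pi)$, whose slope is $0$. Condition (i) holds if $\pi$ has rank one. Condition (ii) holds if $\pi$ has rank two, since $0<\delta(\pi)-1$.

The resulting function lies in $\Lambda$, and by (NV) it is nonzero on each component of $X$. Hence the pair is good. So (G) holds in all cases, and the Main Theorem is proved. ∎
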